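\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\mdim}{\operatorname{mdim}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}

\title{$\mathcal{Z}$-stability of crossed products and\\
Rohlin lemmas for single group elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
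\maketitle

\begin{abstract}
We show that a minimal action of a countable amenable group has Rohlin towers
with dynamically negligible remainder if and only if each single group element
satisfies a Rohlin lemma. Consequently, for every torsion-free amenable group,
a totally minimal action of mean dimension zero has a $\mathcal{Z}$-stable
crossed product. We then show that an element without fixed points can fail
not only the Rohlin lemma, but also the comparison of projections expected
from it. For every $N$ there is a minimal topologically free action of a
locally finite group, with an involution $s$ without fixed points, such that
the unit of the crossed product is not subequivalent to $N$ copies of the
projection $(1-\lambda_s)/2$. The main tool is a Borsuk-Ulam theorem for finite
$2$-groups in which the dimensions do not depend on the number of generators.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
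\section{Introduction}

A $C^*$-algebra is $\mathcal{Z}$-stable when it absorbs the Jiang-Su algebra
$\mathcal{Z}$ tensorially. H. Matui and Y. Sato \cite{MS} showed that this
property passes to crossed products by strongly outer actions of elementary
amenable groups, for unital simple separable nuclear stably finite algebras
with finitely many extremal traces. Their proof first turns strong outerness,
which is a condition on single group elements, into Rohlin towers for the whole
group, and then turns towers into $\mathcal{Z}$-stability. For actions on such
algebras, the restrictions on the amenable group and on the traces have now been
removed \cite{OA1}.

For commutative coefficients the problem is open. One expects
$C(X)\rtimes\Gamma$ to be $\mathcal{Z}$-stable whenever a countably infinite
amenable group $\Gamma$ acts freely and minimally with mean dimension zero
(see \cite{G} for a survey). G. A. Elliott and Z. Niu \cite{EN} proved this for
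$\Z$, where the converse also holds \cite{OA2}. Niu \cite{N1,N2} reduced the
general case to the existence of Rohlin towers and a comparison property, and
verified both for $\Z^d$ \cite{N3}. Towers were obtained for further groups by
P. Naryshkin \cite{Na2}, and under a dimension condition on the invariant
measures in \cite{ELNW}. Building on \cite{K,KS}, E. Glasner and C. Liu
\cite{GL} settled the case of finite dimensional $X$ for all amenable groups.
\emph{We neither prove nor disprove the general conjecture.} We study how much
of the passage from single elements to towers survives for commutative
coefficients.

The first half of the paper is positive. We define a Rohlin property (R) for a
minimal action and for a single group element (Definition \ref{defR}), and
prove that the action has (R) exactly when all non-trivial elements do (Theorem
\ref{cyclic}). If every non-trivial element acts minimally, it follows that the
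radius of comparison of $C(X)\rtimes\Gamma$ is at most half the mean dimension,
and that mean dimension zero implies $\mathcal{Z}$-stability (Corollary
\ref{total}). This applies to every torsion-free amenable group. The proof is
short. It pulls back the tilings of \cite{GL} along colorings with small
boundary, in the spirit of \cite{KS}.

The second half, which is the main part of the work, concerns the hypothesis on
single elements. Let $s\in\Gamma$ be an involution without fixed points, and let
$\lambda_s$ be its unitary in the crossed product. The projection
$p=(1-\lambda_s)/2$ has value $1/2$ under every tracial state. For each $N$ we
construct a minimal topologically free action of a locally finite group, of mean
dimension zero, for which $1$ is not subequivalent to $N$ copies of $p$ (Theorem
\ref{main}). The action is not free, so it is not a counterexample to the
conjecture. It shows that the freeness of $s$, even together with minimality
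and topological freeness, gives no bound on the number of copies needed.

The obstruction is a Borsuk-Ulam theorem (Theorem \ref{BU}). Let $W$ be a finite
group generated by $n$ involutions. Label the oriented edges of its Cayley graph
antisymmetrically by unit vectors in $\R^{v+2}$. We find $2$-groups $W$, with $n$
arbitrarily large, for which every equivariant map from such labelings to
antisymmetric $\R^v$-valued labelings has a zero. It is essential that the loss
of two dimensions does not grow with $n$, that the groups map to one another,
and that the obstruction survives the addition of a trivial bundle. The groups
are built from iterated coverings of graphs, and error correcting codes force
the iteration to stop (Lemma \ref{stop}).

Equivariant topology was used to obstruct towers and embeddings in
\cite{TTY,DL}. Those systems are not minimal. Our inductive limit follows the
pattern of J. Villadsen \cite{V} and of J. Giol and D. Kerr \cite{GK}. Minimal
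topologically free actions of amenable groups in which fixed point sets have
positive measure were constructed by M. Joseph \cite{J}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}

\subsection{Notations}

We write $[n]=\{1,\dots,n\}$ and $\F=\Z/2\Z$. Throughout, $\Gamma$ is a countably
infinite amenable group acting minimally on an infinite compact metrizable space
$X$, and $M(X)$ is the set of invariant probability measures. A non-empty finite
set $K\subset\Gamma$ is $(F,\ep)$-invariant if
$\lvert K\cap\bigcap_{g\in F}g^{-1}K\rvert\geq(1-\ep)\lvert K\rvert$.

A castle is a finite family $(K_i,V_i)_i$ of finite sets $K_i\subset\Gamma$ (the
shapes) and open sets $V_i$ such that the levels $tV_i$, $t\in K_i$, are
pairwise disjoint. Its remainder is the complement of the union of the levels.
For a closed set $C$ and an open set $B$, we write $C\prec B$ if $C$ is covered
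by finitely many open sets $U_i$ having pairwise disjoint translates
$g_iU_i\subset B$. The action has comparison if $C\prec B$ whenever
$\mu(C)<\mu(B)$ for all $\mu\in M(X)$.

Let $B$ be a non-empty open set. Then $\inf_{\mu\in M(X)}\mu(B)>0$. Since $X$ has
no isolated points and all orbits are dense, for each $M\in\N$ there is a
non-empty open set $B_0\subset B$ whose closure has $M$ disjoint translates in
$B$. In particular $\mu(\overline{B_0})\leq1/M$ for all $\mu\in M(X)$.

\subsection{The property (R)}

\begin{definition}\label{defR}
\begin{enumerate}
\item The action has the property (R) if, for any finite $F\subset\Gamma$,
$\ep>0$ and non-empty open set $B$, there is a castle with $(F,\ep)$-invariant
shapes whose remainder $C$ satisfies $C\prec B$.
\item An element $g\in\Gamma$ has the property (R) if there is $q\in\N$ such that,
for any non-empty open set $B$, there are disjoint open sets $U_1,\dots,U_q$ with
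$gU_j\cap U_j=\emptyset$ and $X\setminus\bigcup_jU_j\prec B$.
\end{enumerate}
\end{definition}

The first condition is a form of the property URPC of \cite{Na2}. It implies the
uniform Rohlin property of \cite{N1}, which asks only that $\mu(C)<\ep$ for all
$\mu\in M(X)$. We use the following known results.

\begin{theorem}\label{known}
\begin{enumerate}
\item {\rm(\cite[Corollary 7.1]{GL}, \cite[Theorem 10.2]{K})} A free action of
$\Gamma$ on a zero-dimensional compact metrizable space has, for any $F$ and
$\ep$, a castle with $(F,\ep)$-invariant shapes and empty remainder.
\item {\rm(\cite{Na1})} Every minimal action of $\Z$ on a compact metrizable
space has comparison.
\item {\rm(\cite{N1,N2,LN})} Suppose that a free minimal action of $\Gamma$ has
the uniform Rohlin property and comparison. Then $C(X)\rtimes\Gamma$ has stable
rank one and radius of comparison at most $\mdim(X,\Gamma)/2$. It is
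$\mathcal{Z}$-stable if $\mdim(X,\Gamma)=0$.
\end{enumerate}
\end{theorem}

The papers in (3) assume Cuntz comparison of open sets, which follows from
comparison by \cite[Lemma 12.3]{K}.

\subsection{Permutation complexes}

The material of this subsection is needed in Section 5. Chain complexes and
cohomology have coefficients in $\F$.

Let $K$ be a finite $2$-group. A permutation complex is a bounded complex $M$ of
finite dimensional $\F K$-modules with $K$-invariant bases. For $L\leq K$, let
$M[L]$ be the span of the $L$-fixed basis vectors. For a linear map $g$, let
$g[L]$ be the corresponding submatrix. Non-trivial $L$-orbits have even size, so
$(gg')[L]=g[L]g'[L]$ for $L$-equivariant maps. Thus $M[L]$ is a complex, called
the Brauer quotient. This construction commutes with $\otimes$ and $\Hom$. It
should not be confused with the complex $M^L$ of invariant vectors.

The cellular complex $C(Y)$ of a finite $K$-CW complex is a permutation complex
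with $C(Y)[L]=C(Y^L)$. For a real representation $U$, we let $P(U)$ be the reduced
complex of the one-point compactification $S^U$. We may take
$P(U\oplus U')=P(U)\otimes P(U')$.

The next lemma is due to S. Bouc \cite{B}. Its proof is short, so we recall it.

\begin{lemma}\label{Bouc}
Suppose $H_i(M[L])=0$ for all $i>i_0$ and $L\leq K$. Then $M$ is equivariantly
homotopy equivalent to a permutation complex which vanishes in degrees $i>i_0$
and in all degrees where $M$ vanishes.
\end{lemma}
\begin{proof}
Suppose that the top degree $i$ of $M$ exceeds $i_0$. Take a transitive summand
$\F[K/L]$ of $M_i$ and let $N$ be the normalizer of $L$. The differential is
injective on $\F[K/L][L]=\F[N/L]$, which has a simple socle. Hence, for some
transitive summand $\F[K/L']$ of $M_{i-1}$, the component
$\F[N/L]\to\F[(K/L')^L]$ is injective. So $N/L$ has a free orbit in $(K/L')^L$.
The stabilizer $L''\geq L$ of a point in this orbit satisfies $L''\cap N=L$.
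Since $L''$ is a $2$-group, $L''=L$.

The component $\F[K/L]\to\F[K/L']$ is therefore an endomorphism of an
indecomposable module. It is not nilpotent, since its Brauer quotient at $L$ is
injective. So it is invertible, and we can split off the contractible complex
formed by these two summands. Now repeat.
\end{proof}

\begin{corollary}\label{cancel}
\begin{enumerate}
\item If $H_i(M[L])=0$ for all $i>0$ and $L\leq K$, and $H_0(M)=\F$, then
$H_0(M^K)\to H_0(M)$ is an isomorphism.
\item For any representation $U$, the complexes $\Hom(M,M')$ and
$\Hom(M\otimes P(U),M'\otimes P(U))$ are equivariantly homotopy equivalent.
\end{enumerate}
\end{corollary}
\begin{proof}
In (1) we may assume $M_i=0$ for $i>0$, and then $H_0(M^K)=H_0(M)^K$. For (2),
all Brauer quotients of the cone of $\F\to\Hom(P(U),P(U))$ are acyclic. So this
cone is contractible by Lemma \ref{Bouc}.
\end{proof}

\begin{lemma}\label{vanish}
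Let $U$ be a faithful real representation of $Q=\F^r$. Then
$\tilde H^q(S^U/Q)=0$ for $q<r+\dim U^Q$.
\end{lemma}
\begin{proof}
We use induction on $\dim U$, the case $U=0$ being trivial. A trivial summand of
$U$ suspends the orbit space, so assume $U^Q=0$. If $\dim U=r$, then $S^U/Q$ is the
one-point compactification of a closed orthant, which is contractible. Otherwise
$U=U'\oplus\chi$, where $U'$ is faithful and $\chi$ is a non-trivial character.
The conclusion follows from the cofiber sequence
$S^{U'}/\Ker\chi\to S^{U'}/Q\to S^U/Q$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{$\mathcal{Z}$-stability of crossed products}

This section is devoted to Theorem \ref{cyclic} and Corollary \ref{total}.

\begin{lemma}\label{sort}
Let $C_1,\dots,C_k$ be compact and $B_1,\dots,B_l$ be open subsets of $X$ with
$\sum_i1_{C_i}\leq\sum_j1_{B_j}$. Then $C_i=\bigcup_jC_{ij}$ for some compact
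sets $C_{ij}\subset B_j$ such that $C_{1j},\dots,C_{kj}$ are disjoint for each
$j$.
\end{lemma}
\begin{proof}
We use induction on $l$. The set $T$ where $\sum_i1_{C_i}>\sum_{j<l}1_{B_j}$ is a
compact subset of $B_l$. On $T$ we have $\sum_i1_{C_i}=1+\sum_{j<l}1_{B_j}$, so
this function is continuous on $T$. Each $1_{C_i}$ is upper semicontinuous, and
hence it too is continuous on $T$. Thus $T$ is a disjoint union of compact sets
$T_i\subset C_i$. Choose open sets $O_i\supset T_i$ with disjoint closures in
$B_l$. Put $C_{il}=C_i\cap\overline{O_i}$, and apply the induction hypothesis to
the sets $C_i\setminus O_i$.
\end{proof}

\begin{proposition}\label{comp}
An action with the property (R) has comparison.
\end{proposition}
\begin{proof}
Suppose $\mu(C)<\mu(B)$ for all $\mu\in M(X)$. The difference is lower
semicontinuous in $\mu$, hence bounded away from zero. So there are disjoint
non-empty open sets $B_0,B_1\subset B$ with $\mu(C)<\mu(B_1)$ for all $\mu$. Every
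sufficiently invariant $K$ satisfies
\[
\sum_{t\in K}1_C(tx)\leq\sum_{t\in K}1_{B_1}(tx)\quad\forall x\in X,
\]
for otherwise a limit of empirical measures would have $\mu(C)\geq\mu(B_1)$.

Take a castle with such shapes whose remainder is $\prec B_0$. Let $O$ be the
union of the open sets which witness this. For each tower $(K,V)$, apply Lemma
\ref{sort} to the compact sets $V\cap t^{-1}(C\setminus O)$ and the open sets
$V\cap t^{-1}B_1$, $t\in K$. This covers $C\setminus O$ by finitely many compact
sets with disjoint translates in $B_1$. Enlarging them slightly, we obtain
$C\prec B$.
\end{proof}

\begin{theorem}\label{cyclic}
A minimal action of a countably infinite amenable group $\Gamma$ on an infinite
compact metrizable space has the property (R) if and only if every
$g\in\Gamma\setminus\{1\}$ has the property (R).
\end{theorem}
\begin{proof}
Suppose that the action has (R), and let $g\neq1$. Take a castle with
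$(\{g\},\ep)$-invariant shapes whose remainder has measure less than $\ep$ for all
$\mu\in M(X)$. Color $\Gamma$ with three colors so that $t$ and $gt$ always
differ. Let $U_j$ be the union of the levels $tV_i$ for which
$t\in K_i\cap g^{-1}K_i$ has color $j$. Then $gU_j\cap U_j=\emptyset$, and the
complement of $\bigcup_jU_j$ has measure less than $2\ep$. By Proposition
\ref{comp}, $g$ has (R).

Conversely, suppose that each $g\neq1$ has (R) with a constant $q_g\geq3$. Let
$\Omega$ be the space of maps $c$ on $(\Gamma\setminus\{1\})\times\Gamma$ with
\[
c(g,h)\in[q_g]\quad\text{and}\quad c(g,gh)\neq c(g,h).
\]
It is compact and zero-dimensional, and the action $(tc)(g,h)=c(g,ht)$ is free.
Since $q_g\geq3$, any partial map satisfying these conditions extends to an
element of $\Omega$. By Theorem \ref{known} (1), $\Omega$ has a castle
$(K_i,V_i)_i$ with $(F,\ep)$-invariant shapes and empty remainder. Its levels are
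clopen, so they depend only on the coordinates in a finite set $S\times L$. Put
$K=\bigcup_iK_i$ and $L'=LKK^{-1}$.

Given $B$, choose a non-empty open set $B_0$ with $\lvert S\rvert\lvert L'\rvert$
disjoint translates in $B$. For $g\in S$, choose sets $U_{g,j}$ as in Definition
\ref{defR} (2), whose union has complement $D_g\prec B_0$. Put
$D=\bigcup_{g\in S}D_g$, so that $L'^{-1}D\prec B$. For $x\in X$, define a partial
map by $c_x(g,h)=j$ if $hx\in U_{g,j}$. Outside $L^{-1}D$, the restriction
$c_x|S\times L$ is defined and locally constant in $x$, and it determines a level
of $\Omega$. Let $Y_{i,t}$ be the set of $x$ for which this level is $tV_i$. These
sets are open and disjoint. So the sets $V_i'=\bigcap_{t\in K_i}t^{-1}Y_{i,t}$
give a castle $(K_i,V'_i)_i$ in $X$.

Let $x\notin L'^{-1}D$. Extend $c_x|S\times L'$ to $c\in\Omega$, and let $t_0V_i$
be the level containing $c$. For $t\in K_i$, the maps $c_{tt_0^{-1}x}$ and
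$tt_0^{-1}c$ agree on $S\times L$, and so $tt_0^{-1}x\in Y_{i,t}$. Hence
$x\in t_0V_i'$. The remainder is thus contained in $L'^{-1}D$.
\end{proof}

We call an action totally minimal if every $g\neq1$ acts minimally.

\begin{corollary}\label{total}
Let $\Gamma$ be a non-trivial countable torsion-free amenable group. Suppose that
a minimal action of $\Gamma$ on $X$ has an infinite totally minimal factor. Then
$C(X)\rtimes\Gamma$ has stable rank one and radius of comparison at most
$\mdim(X,\Gamma)/2$. If $\mdim(X,\Gamma)=0$, then it is $\mathcal{Z}$-stable.
\end{corollary}
\begin{proof}
Let $\varphi:X\to Y$ be the factor. Both actions are free. By Theorem
\ref{cyclic}, Proposition \ref{comp} and Theorem \ref{known} (3), it is enough to
show that each $g\neq1$ has (R) on $X$.

We first work on $Y$, with a function introduced by E. Lindenstrauss \cite{L}.
Let $M\geq2$. Take a continuous $\theta:Y\to[0,1]$ which equals $1$ on a non-empty
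open set and whose support $E$ has disjoint translates $E,gE,\dots,g^ME$. Since
$g$ is minimal,
\[
\psi(y)=\Bigl(1+\frac1M\Bigr)\sum_{k\geq0}\prod_{i=0}^k(1-\theta(g^iy))
\]
is a finite sum of continuous functions. Outside $E$ we have
$\psi(y)=\psi(gy)+1+1/M$. Put $D=E\cup\psi^{-1}(\Z)$ and
\[
U_j=\{y\notin D\mid\lfloor\psi(y)\rfloor\equiv j\bmod3\}.
\]
Then $gU_j\cap U_j=\emptyset$. Among $M$ consecutive points of a $g$-orbit, at
most three lie in $D$. By Theorem \ref{known} (2), for any non-empty open set
$B'\subset Y$, we get $D\prec B'$ once $M$ is large.

Now let $B\subset X$ be open and non-empty, and choose a finite set $T$ with
$X=\bigcup_{t\in T}t^{-1}B$. Take $B'$ so that the sets $tB'$, $t\in T$, are
disjoint. Then $D\prec B'$ implies $\varphi^{-1}(D)\prec B$, and the sets
$\varphi^{-1}(U_j)$ are as required.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
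\section{Finite $2$-groups generated by involutions}

In this section we construct the groups for the Borsuk-Ulam theorem. To each
chain of sets of edges we attach a covering of a graph. Lemma \ref{vanish} will
require its deck group to have large rank. On the other hand, every covering
creates new chains, and this process must stop. Codes of small redundancy allow
us to meet both requirements.

\subsection{A termination lemma}

Let $H=H_n=\langle s_1,\dots,s_n\mid s_i^2=1\rangle$. It acts from the left on its
Cayley tree, whose edges are the pairs $e=\{h,hs_i\}$. The only non-trivial
element preserving $e$ is $s_e=hs_ih^{-1}$. We call a subgroup $K$ open if it
contains a normal subgroup of $H$ whose index is a power of two. Put
\[
O(K)=\{e\mid s_e\notin K\},\qquad f(K)=\text{the number of $K$-orbits in $O(K)$}.
\]
The quotient of the tree by $K$ is connected, and only the edges in $O(K)$ can
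join distinct vertices of it. Hence
\begin{equation}\label{conn}
[H:K]-1\leq f(K).
\end{equation}
For a $K$-invariant set $A$ of edges, put
\[
\nu(A)=[H:K]^{-1}\,\lvert\{(Kh,i)\mid\{h,hs_i\}\in A\}\rvert\in[0,n].
\]
This does not depend on $K$. It is additive, strictly monotone and
$H$-invariant.

Sums of sets will mean symmetric differences. For a $K$-invariant set $w$ of edges
and $k\in K$, let $\chi_w(k)\in\F$ be the parity of the number of edges of $w$ on
the path from a vertex $h$ to $kh$. This is independent of $h$. The map
$\chi_w:K\to\F$ is a homomorphism, it is additive in $w$, and
\begin{equation}\label{chi}
\chi_w(s_e)=1_w(e)\quad\text{for }e\notin O(K).
\end{equation}

Fix $\eta>0$. Choose $\ep>0$ and $N_0\geq2$ so that $\ep N\geq2$ and
$\sum_{i\leq\ep N}\binom{nN}{i}<2^{\lfloor\eta N/2\rfloor}$ for all $N\geq N_0$.
Let $N\geq N_0$ be a power of two. By the greedy argument of Gilbert and
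Varshamov, we can attach to each $t\in[0,n]$ with reduced denominator $N$ a vector
$\kappa(t)\in\F^{\lfloor\eta N/2\rfloor}$, so that no non-empty set of at most
$\ep N$ of these vectors has sum zero. We use separate direct summands for
different $N$, and put $\kappa(t)=0$ for dyadic $t$ with denominator less than
$N_0$. For every power of two $N$,
\begin{equation}\label{red}
\dim\operatorname{span}\{\kappa(t)\mid t\in[0,n]\cap N^{-1}\Z\}\leq\eta(N-1).
\end{equation}

Fix a decreasing cofinal sequence $(H^{(k)})_k$ of open normal subgroups. For an
open subgroup $K$, let $R_k(K)$ be the largest $H^{(k)}$-invariant subset of
$O(K)$. Put $R(K)=R_k(K)$, where $k$ is the least number with
$\nu(O(K)\setminus R_k(K))\leq\ep/4$. The set $R(K)$ is $K$-invariant, and
$R(hKh^{-1})=hR(K)$.

A finite family $(A_i)_i$ of $K$-invariant sets is \emph{$K$-admissible} if
\[
\sum_i\kappa(\nu(A_i\setminus R(K)))=0.
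\]
Its \emph{word} is $(\sum_iA_i)\setminus O(K)$. By a chain we mean a collection
of sets totally ordered by inclusion. For a chain $\pi$ of $K$-invariant sets, let
$L^0(K,\pi)$ be the intersection of the kernels of $\chi_w:K\to\F$, where $w$ runs
over the words of the $K$-admissible subfamilies of $\pi$. These words form a
group, and $L^0(K,\pi)$ is open.

\begin{lemma}\label{stop}
There is a number $b(n,\eta)\geq2$ with the following property. For
$j=1,\dots,r$, let $K_j$ be an open subgroup and $\pi_j$ a chain of
$K_j$-invariant sets. Suppose that the $K_j$ are totally ordered by inclusion,
that $\bigcup_j\pi_j$ is a chain, and that
\[
K_j\supset\bigcap_{i<j}L^0(K_i,\pi_i)\quad\forall j,
\]
so that $K_1=H$. Then $\bigcap_jL^0(K_j,\pi_j)$ has index at most $b(n,\eta)$.
\end{lemma}
\begin{proof}
Repeated pairs $(K_j,\pi_j)$ may be deleted, and a given sequence can be extended
by one term in only finitely many ways. By K\"onig's lemma, it suffices to exclude
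an infinite sequence of distinct pairs. Suppose that one exists. Then
$[H:K_j]\to\infty$, and for each $i$ we have $K_j\subset K_i$ for all large $j$.

\emph{The sets $R(K_j)$ stabilize.}
Let $\nu_\infty=\sup_j\nu(O(K_j))$. Choose $i$ with
$\nu(O(K_i))>\nu_\infty-\ep/4$, and $k_0$ with $H^{(k_0)}\subset K_i$. For large
$j$, the number $k$ in the definition of $R(K_j)$ is at most $k_0$. For fixed
$k\leq k_0$, the set $R_k(K)$ increases as $K$ decreases, and it has finitely many
possible values. So $R_k(K_j)$ is eventually constant. After that,
$\nu(O(K)\setminus R_k(K))$ increases as $K$ decreases through the $K_j$. So the
inequality $\nu(O(K_j)\setminus R_k(K_j))\leq\ep/4$ is eventually always true or
always false. Hence there are $j_0$ and $R$ such that $R(K_j)=R$ for $j>j_0$.
Moreover $\nu_\infty-\nu(R)\leq\ep/4$.

\emph{The sets $O(K_j)$ stabilize.}
Put $K_j'=K_1\cap\dots\cap K_j$, which is one of the $K_i$. By hypothesis,
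$K'_{j+1}$ is the intersection of the kernels of some characters $\chi_w$ of
$K'_j$. Here $w=\sum_{i\leq j}w_i$, and $w_i$ is the word of a $K_i$-admissible
subfamily of $\pi_i$. We say that these $w$ are used at step $j$. Let $\tilde w$
be the sum of all members of these subfamilies. It agrees with $w$ outside
$O(K'_j)$. So \eqref{chi} gives
\begin{equation}\label{grow}
O(K'_{j+1})=O(K'_j)\cup\bigcup_{w\text{ used}}\tilde w.
\end{equation}

Let $j>j_0$, and let $w$ be used at step $j$. By \eqref{grow},
$\nu(\tilde w\setminus R)\leq\ep/4$. The sets $A\setminus R$,
$A\in\bigcup_i\pi_i$, form a chain, so each is determined by its measure $t$.
Denote it by $A_t$. Then $\tilde w\setminus R=\sum_{t\in J}A_t$, where $J=J'+J''$
is split into the contributions from $i\leq j_0$ and from $i>j_0$. The
denominators in $J'$ are at most $N_1=[H:K'_{j_0+1}]$, while
$\sum_{t\in J''}\kappa(t)=0$.

Suppose that the largest denominator $N$ in $J$ exceeds $\max\{N_0,N_1\}$. The
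elements of $J$ with denominator $N$ are those of $J''$, and so there are more
than $\ep N$ of them. Writing $J=\{t_1>t_2>\cdots\}$, we get
\[
\nu(\tilde w\setminus R)\geq(t_1-t_2)+(t_3-t_4)+\dots
\geq\frac{\lfloor\lvert J\rvert/2\rfloor}{N}\geq\frac\ep3,
\]
a contradiction. Thus the denominators in $J$ are bounded, and
$\tilde w\setminus R$ has only finitely many possible values. By \eqref{grow},
$O(K'_j)$ is eventually equal to a fixed set $O$.

\emph{The groups $K'_j$ stabilize.}
Choose $j_1$ such that $O(K'_{j_1})=O$ and $O(K_i)=O$ for all $i>j_1$. Let $w$ be
used at a step $j\geq j_1$. Then $w\subset O$ by \eqref{grow}, whereas
$w_i\cap O=\emptyset$ for $i>j_1$. Hence $w=O\cap\sum_{i\leq j_1}w_i$ is
$K'_{j_1}$-invariant, and $\chi_w$ extends to $K'_{j_1}$. By induction, every
$K'_j$ contains the common kernel of all homomorphisms $K'_{j_1}\to\F$. This
kernel has finite index, which contradicts $[H:K_j]\to\infty$.
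\end{proof}

\subsection{The groups $W_m$}

Let $1=n_0,n_1,n_2,\dots$ be integers, each dividing the next. On $H_{n_l}$ we fix
the choices of the previous subsection with $\eta_l=2^{-l-1}$, and we put
$b_l=b(n_l,\eta_l)$.

Fix $m$ and let $H=H_{n_m}$. For $l\leq m$, divide the generators into consecutive
intervals of length $n_l$. The subgroup $P$ generated by such an interval is
identified with $H_{n_l}$. A coset $hP$ is called a cluster of level $l$. We
identify it with the Cayley tree of $P$ by left multiplication by $h$. Every edge
lies in exactly one cluster of each level. The restriction of a set $A$ of edges
to $hP$ consists of the edges of $P$ lying in $h^{-1}A$. The restriction of a
subgroup $K$ is $P\cap h^{-1}Kh$.

Consider the open subgroups of $H$ whose restriction to every cluster of every
level $l\leq m$ has index at most $b_l$. There are finitely many of them, as one
sees from $l=m$, and they are permuted by conjugation. Let $N_m$ be their
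intersection, and put
\[
W_m=H_{n_m}/N_m.
\]
This is a finite $2$-group which depends only on $n_0,\dots,n_m$. Each $s_i$ has
order two in $W_m$, because the words of even length form one of the subgroups
considered. Each of the subgroups defining $N_{m+1}$ restricts, on a cluster of
level $m$, to one of those defining $N_m$. So we obtain homomorphisms
\begin{equation}\label{beta}
\beta_j:W_m\to W_{m+1},\quad\beta_j(s_i)=s_{(j-1)n_m+i},
\qquad j\in[n_{m+1}/n_m].
\end{equation}

Let $E$ be the set of $N_m$-orbits of edges. We regard subsets of $E$ as sets of
edges of the tree. A \emph{flag} is a non-empty chain $\pi$ of non-empty subsets of
$E$. Let $K(\pi)\leq H$ be its stabilizer, which preserves each member of $\pi$.
A subfamily of $\pi$ is \emph{allowed} if, on every cluster of every level, its
restriction is admissible for the restriction of $K(\pi)$. Here restricted sets
are counted with multiplicity. The condition does not depend on the representative
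$h$ of the cluster. Put
\[
L(\pi)=\bigcap\Ker(\chi_w:K(\pi)\to\F),
\]
where $w$ runs over the words of the allowed subfamilies. Then
$L(h\pi)=hL(\pi)h^{-1}$.

Let $\Delta$ be the simplicial complex whose vertices are the flags and whose
simplices are the chains of flags. It is the second barycentric subdivision of the
simplex on $E$. For a simplex $\tau$ with $\lvert\tau\rvert$ vertices, put
\[
K_\tau=\bigcap_{\pi\in\tau}K(\pi),\qquad L_\tau=\bigcap_{\pi\in\tau}L(\pi),
\]
and let $\supp\tau\subset E$ be the union of all sets occurring in $\tau$. We
include $\tau=\emptyset$, with $K_\emptyset=L_\emptyset=H$. The group $K_\tau$ is
the stabilizer of $\tau$, the subgroup $L_\tau$ is normal in it, and
$K_\tau/L_\tau$ is elementary abelian.

\begin{definition}
A simplex $\tau$ is \emph{reachable} if its vertices can be listed as
$\pi_1,\dots,\pi_r$, not necessarily in the order of inclusion, so that
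$K(\pi_j)\supset\bigcap_{i<j}L(\pi_i)$ for all $j$. The empty simplex is
reachable.
\end{definition}

\begin{proposition}\label{flags}
Let $\tau$ be a reachable simplex.
\begin{enumerate}
\item If $\tau'\supset\tau$ has one more vertex and is fixed by $L_\tau$, then
$\tau'$ is reachable.
\item $O(L_\tau)\subset\supp\tau$.
\item $N_m\subset L_\tau$.
\item $\lvert\tau\rvert\leq\rank(K_\tau/L_\tau)+2f(K_\tau)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) List the new vertex last.

(2) Let $e\notin\supp\tau$. If $s_e$ lies in $L(\pi_i)$ for all $i<j$, then it lies
in $K(\pi_j)$, and hence in $L(\pi_j)$ by \eqref{chi}. So $s_e\in L_\tau$.

(3) Fix a cluster of level $l$, and let $(K_j,\bar\pi_j)$ be the restriction of
$(K(\pi_j),\pi_j)$. The word of an allowed subfamily restricts to the word of a
$K_j$-admissible subfamily of $\bar\pi_j$, and the characters $\chi_w$ restrict
accordingly. So the restriction of $L(\pi_j)$ contains $L^0(K_j,\bar\pi_j)$.
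Lemma \ref{stop} therefore applies to $(K_j,\bar\pi_j)_j$, and the restriction of
$L_\tau$ has index at most $b_l$. Thus $L_\tau$ is one of the subgroups defining
$N_m$.

(4) Assume $\tau\neq\emptyset$, and let $\pi$ be its largest flag. Then
$\lvert\tau\rvert\leq\lvert\pi\rvert$, and $K=K(\pi)$ equals $K_\tau$. The
subfamilies of $\pi$ form a vector space of dimension $\lvert\pi\rvert$. Consider a
cluster of level $l$ on which $K$ restricts to $K'$. By \eqref{red} and
\eqref{conn}, it imposes at most $\eta_lf(K')$ linear conditions on allowed
subfamilies. Clusters in the same $K$-orbit impose the same conditions. For each
level, the numbers $f(K')$, summed over the $K$-orbits of clusters, add up to
$f(K)$. Since $\sum_l\eta_l\leq1$, the allowed subfamilies form a space of
dimension at least $\lvert\pi\rvert-f(K)$.

Distinct subfamilies of $\pi$ have distinct sums. Deleting $O(K)$ from these sums
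lowers the dimension by at most $f(K)$. Finally, $w\mapsto\chi_w$ is injective on
words by \eqref{chi}. Hence $\rank(K/L(\pi))\geq\lvert\pi\rvert-2f(K)$, and
$L_\tau\subset L(\pi)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Borsuk-Ulam theorem}

Our aim in this section is Theorem \ref{BU}. We fix $m$ and $v\geq1$, and write
$W=W_m$, $n=n_m$. Subgroups of $H$ containing $N_m$ are regarded as subgroups of
$W$. Let
\[
V_k=\{\xi:W\times[n]\to\R^k\mid\xi(hs_i,i)=-\xi(h,i)\},
\]
on which $W$ acts by left translation. For $L\leq W$ we have
$\dim V_k^L=kf(L)$. For the edge $e=\{h,hs_i\}\in E$, let $\lVert\xi\rVert_e$ be
the maximum norm of $\xi(h,i)$. Put $V=V_v$ and
\[
Z_m=\{\xi\in V_{v+2}\mid\lVert\xi\rVert_e=1\quad\forall e\in E\}.
\]
Thus $Z_m$ is a product of spheres $S^{v+1}$, one for each edge. For any $W$-CW
complex $Y$, let $\iota:C(Y)\to P(V)$ be the chain map induced by the constant map
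with value $0\in S^V$. This is the Euler class of $V$ in Bredon cohomology.

\begin{proposition}\label{Euler}
The map $\iota:C(Z_m)\to P(V)$ is not equivariantly null-homotopic.
\end{proposition}
\begin{proof}
Let $D$ be the cube $\{\xi\in V_{v+2}\mid\lVert\xi\rVert_e\leq1\ \forall e\}$ with
its barycentric subdivision. For $A\subset E$, let $\partial_AD$ be the subcomplex
where $\lVert\xi\rVert_e=1$ for some $e\in A$. For a cell $x$, let $I(x)$ be the
set of $e$ such that $x\not\subset\partial_{\{e\}}D$. This set decreases on passing
to faces, and it is empty exactly when $x\subset Z_m$.

Let $\hat C$ be the augmented chain complex of $\Delta$, with $\tau$ placed in
degree $\lvert\tau\rvert$. Let $\hat C_A$ be the subcomplex spanned by the $\tau$
with $\supp\tau\subset A$. For $A\neq\emptyset$ it comes from a subdivided simplex,
so it is contractible, equivariantly for the stabilizer of $A$. Let $T$ be the
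complex of equivariant maps $g:C(D)\to P(V)\otimes\hat C$ such that
$g(x)\in P(V)\otimes\hat C_{I(x)}$ for all cells $x$. Writing
$g=\sum_\tau g_\tau\otimes\tau$, we identify $T$ with the equivariant families of
elements
\[
g_\tau\in M_\tau=\Hom(C(D,\partial_{\supp\tau}D),P(V)).
\]
The differential is $(dg)_\tau=dg_\tau+\sum_{\tau'}g_{\tau'}$, where
$\tau'\supset\tau$ has one more vertex.

Let $\tau$ be reachable. The matrices $g_{\tau'}[L_\tau]$ agree for $\tau'$ in the
same $L_\tau$-orbit. Therefore
\begin{equation}\label{diff}
(dg)_\tau[L_\tau]=d(g_\tau[L_\tau])
+\sum_{\tau'\text{ fixed by }L_\tau}g_{\tau'}[L_\tau].
\end{equation}
The $\tau'$ in this sum are reachable by Proposition \ref{flags} (1). Since
$L_{\tau'}\subset L_\tau$, the matrix $g_{\tau'}[L_\tau]$ is a submatrix of
$g_{\tau'}[L_{\tau'}]$.

We claim that, for every non-empty reachable $\tau$,
\begin{equation}\label{zero}
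H_{1-\lvert\tau\rvert}(M_\tau[L_\tau]^{K_\tau})=0.
\end{equation}
Put $Q=K_\tau/L_\tau$ and $U=V_1^{L_\tau}$. The representation $U$ of $Q$ is
faithful. Indeed, if $Q\neq1$, there is an edge $\{h,hs_i\}\in O(L_\tau)$. The
vector which is $1$ on $L_\tau h\times\{i\}$, $-1$ on $L_\tau hs_i\times\{i\}$ and
zero elsewhere has stabilizer $L_\tau$. The fixed point set $D^{L_\tau}$ is the
unit ball of $U^{\oplus(v+2)}$. By Proposition \ref{flags} (2), its intersection
with $\partial_{\supp\tau}D$ is its whole boundary. So $M_\tau[L_\tau]$ is
$Q$-homotopy equivalent to $\Hom(P(U^{\oplus(v+2)}),P(U^{\oplus v}))$. By Corollary
\ref{cancel} (2), the group in \eqref{zero} is
$\tilde H^{\lvert\tau\rvert-1}(S^{U\oplus U}/Q)$. As $\dim U^Q=f(K_\tau)$, it
vanishes by Lemma \ref{vanish} and Proposition \ref{flags} (4).

Now suppose that $\iota$ is null-homotopic on $C(Z_m)$. For a cell
$x\not\subset Z_m$, the complex $P(V)\otimes\hat C_{I(x)}$ is contractible,
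equivariantly for the stabilizer of $x$. So we can extend the null-homotopy, one
orbit of cells at a time, to $g\in T$ of degree one with
$dg=\iota\otimes\emptyset$. The component $g_\tau$ has degree $1-\lvert\tau\rvert$.

Suppose that $g_\tau[L_\tau]\neq0$ for some non-empty reachable $\tau$, and let $j$
be the largest value of $\lvert\tau\rvert$ for which this happens. For reachable
$\tau$ with $\lvert\tau\rvert=j$, \eqref{diff} shows that $g_\tau[L_\tau]$ is a
cycle. By \eqref{zero}, it is the boundary of a $K_\tau$-invariant matrix. Choose
these matrices equivariantly in $\tau$, and extend them by zero to elements
$k_\tau\in M_\tau$. Put $k_\tau=0$ for all other $\tau$. Replacing $g$ by $g+dk$
does not change $dg$, and it makes $g_\tau[L_\tau]$ zero for all reachable $\tau$
with $\lvert\tau\rvert\geq j$.

After finitely many steps, \eqref{diff} for $\tau=\emptyset$ reads
$\iota[W]=d(g_\emptyset[W])$. But $D^W=\{0\}$ and $V^W=0$. So $M_\emptyset[W]$ is
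$\F$, concentrated in degree zero, and $\iota[W]=1$. This is a contradiction.
\end{proof}

For the application we need a form of this obstruction which is stable under the
addition of trivial bundles.

\begin{theorem}\label{BU}
Let $R$ be any finite dimensional real representation of $W_m$. There is no
continuous equivariant family of injective linear maps
\[
T_z:\R\oplus R\to V_v\oplus R,\qquad z\in Z_m,
\]
where $\R$ is the trivial representation. In particular, every continuous
equivariant map $Z_m\to V_v$ has a zero.
\end{theorem}
\begin{proof}
Let $\{\pm1\}$ act by scalars on $V\oplus R$ and on the unit sphere $S$ of
$\R\oplus R$. Put
\[
M=\Hom(C(S),P(V\oplus R))^{\{\pm1\}}.
\]
This is a permutation complex for $W$, whose basis consists of the
$\{\pm1\}$-orbits of pairs of cells. If $Y$ is a pointed $W$-CW complex, a
$W\times\{\pm1\}$-map $S_+\wedge Y\to S^{V\oplus R}$ induces an equivariant chain
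map from the reduced complex of $Y$ to $M$. Its homotopy class depends only on the
equivariant homotopy class of the map. We apply this to $Y=S^V$ and
\[
c((u_0,u),\xi)=(\operatorname{sgn}(u_0)\xi,\ u/\lvert u_0\rvert),
\]
where the value is $\infty$ if $u_0=0$. We obtain $c_*:P(V)\to M$.

We claim that $c_*$ has an equivariant left homotopy inverse. Let $L\leq W$. A
basis vector of $M$ is fixed by $L$ exactly when its pair of cells is fixed by the
graph $L_\psi$ of a character $\psi:L\to\{\pm1\}$. The fixed point sets $S_\psi$ of
the groups $L_\psi$ in $S$ are disjoint. Hence
\[
M[L]=\bigoplus_\psi\Hom(C(S_\psi),P((V\oplus R)^{L_\psi}))^{\{\pm1\}}.
\]
The $j$-th homology of the summand for $\psi$ is the cohomology of the projective
space $S_\psi/\{\pm1\}$ in degree $\dim(V\oplus R)^{L_\psi}-j$. Since
$\dim S_\psi\leq\dim R^{L_\psi}$, it vanishes for $j<\dim V^{L_\psi}$. Each
$L$-orbit in $O(L)$ contributes $v$ copies of the regular representation of $L$ to
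$V$. Therefore
\[
\dim V^{L_\psi}\geq vf(L)=\dim V^L.
\]
It follows that $\Hom(M,P(V))[L]$ has no homology in positive degrees.

For $L=1$, the group $H_{\dim V}(M)=\F$ is the top cohomology of $S/\{\pm1\}$. The
image of the fundamental class of $S^V$ under $c_*$ is the class of the collapse
map $S/\{\pm1\}\to S^R$, which is the generator. By Corollary \ref{cancel} (1),
there is an equivariant chain map $\rho:M\to P(V)$ which is an isomorphism on
$H_{\dim V}$. By the same corollary for $\Hom(P(V),P(V))$, the map $\rho c_*$ is
equivariantly homotopic to the identity. This proves the claim.

Suppose that $(T_z)_z$ exists. The map $c(\,\cdot\,,0)$ is equivariantly homotopic
to the constant map $0$, through $(0,u/(\lvert u_0\rvert+t))$, $t\in[0,\infty]$.
On $S\times Z_m$, the constant map $0$ is homotopic to the constant map $\infty$
through $tT_z(u_0,u)$, $t\in[0,\infty]$. Hence $c_*\iota:C(Z_m)\to M$ is
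null-homotopic. So is $\iota\simeq\rho c_*\iota$, contrary to Proposition
\ref{Euler}. The last assertion is the case $R=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{An involution without the property (R)}

We now combine the spaces $Z_m$ into a minimal action.

\begin{theorem}\label{main}
For every $N\geq3$ there are a countable locally finite group $\Gamma$, an
involution $s\in\Gamma$ and a minimal topologically free action of $\Gamma$ on a
compact metrizable space $X$ with the following properties.
\begin{enumerate}
\item The element $s$ has no fixed points, and $\mdim(X,\Gamma)=0$.
\item In $A=C(X)\rtimes\Gamma$, the projection $p=(1-\lambda_s)/2$ has value $1/2$
under every tracial state, but $1$ is not subequivalent to $p\otimes1_N$. In
particular, the simple nuclear algebra $A$ is not $\mathcal{Z}$-stable.
\item For every open set $U$ with $U\cap sU=\emptyset$, there is $\mu\in M(X)$
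with $\mu(U\cup sU)\leq1/N$. In particular, $s$ does not have the property (R).
\end{enumerate}
\end{theorem}
\begin{proof}
Put $v=2N$. We choose the integers $n_m$ inductively, together with finite sets
$\Omega_m\supset[n_m]$ such that
\begin{equation}\label{most}
N(\lvert\Omega_m\rvert-n_m)<\lvert\Omega_m\rvert.
\end{equation}
Put $G_m=W_m\wr\operatorname{Sym}(\Omega_m)$ and $X_m=Z_m\times\Omega_m$. For any
$W_m$-set $Y$, the element $g=((w_\omega)_\omega,\sigma)\in G_m$ acts on
$Y\times\Omega_m$ by $g(y,\omega)=(w_\omega y,\sigma\omega)$. We start with
$\Omega_0=[1]$. Then $G_0=\{1,s\}$ acts antipodally on the sphere $X_0$.

Suppose that stage $m$ is defined. Fix metrics on $X_0,\dots,X_m$, and choose a
non-empty finite set $F_m\subset X_m$ whose image in each $X_l$, $l\leq m$, is
$2^{-m}$-dense in the image of $X_m$. For $k\geq2$, put $n_{m+1}=kn_m$ and
\[
\Omega_{m+1}=(\Omega_m\times[k])\sqcup(G_m\times F_m),
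\]
where $(i,j)\in[n_m]\times[k]$ is identified with $(j-1)n_m+i$. We take $k$ so large
that \eqref{most} holds for $m+1$. Using \eqref{beta}, we embed $G_m$ in $G_{m+1}$
by letting $g=((w_\omega)_\omega,\sigma)$ act as
\[
(y,(\omega,j))\mapsto(\beta_j(w_\omega)y,(\sigma\omega,j)),\qquad
(y,(g',x))\mapsto(y,(gg',x)).
\]
Define $r_j:Z_{m+1}\to Z_m$ by $(r_jz)(h,i)=z(\beta_j(h),(j-1)n_m+i)$. Then
\[
(z,(\omega,j))\mapsto(r_jz,\omega),\qquad(z,(g',x))\mapsto g'x
\]
is a continuous $G_m$-equivariant map $X_{m+1}\to X_m$. The group
$\Gamma=\bigcup_mG_m$ acts on $X=\varprojlim X_m$. By induction, $s\in G_m$ acts by
\begin{equation}\label{loops}
s(y,i)=(s_iy,i)\quad\text{for }i\in[n_m].
\end{equation}

Every $G_{m+1}$-orbit in $X_{m+1}$ meets $Z_{m+1}\times\{(1,x)\}$ for each
$x\in F_m$. On this set, which is mapped to $x$, no non-trivial element of $G_m$
has a fixed point. By the choice of $F_m$, every orbit in $X$ is dense, and every
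$g\neq1$ moves a dense set of points. So the action is minimal and topologically
free, and $A$ is simple by \cite{AS}.

(1) The element $s$ has no fixed points, because it has none in $X_0$. Every open
cover of $X$ is refined by a cover pulled back from some $X_l$. For $m\geq l$, the
join of its $G_m$-translates is pulled back from $X_m$. The sets $G_m$ form a
F{\o}lner sequence, and
\[
\frac{\dim X_m}{\lvert G_m\rvert}
\leq\frac{(v+1)n_m\lvert W_m\rvert}{\lvert W_m\rvert\,n_m!}\to0.
\]
Hence $\mdim(X,\Gamma)=0$.

(2) A partition of unity by functions $\theta_i^2$ with
$\theta_i\cdot(\theta_i\circ s)=0$ shows that every tracial state vanishes on
$\lambda_s$. Suppose that $1$ is subequivalent to $p\otimes1_N$. Since $A$ is the
inductive limit of the algebras $C(X_m)\rtimes G_m$, there are $m$ and
$a_1,\dots,a_N\in C(X_m)\rtimes G_m$ such that $\sum_ja_j^*pa_j$ is invertible.

Write $W=W_m$ and $\mathcal{H}=\ell^2(W\times\Omega_m)$. For $z\in Z_m$, let
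$\varphi_z$ be the representation of $C(X_m)\rtimes G_m$ on $\mathcal{H}$ in which
$G_m$ permutes the basis and a function acts at $(h,\omega)$ by its value at
$(hz,\omega)$. The right translations $u_k(h,\omega)=(hk^{-1},\omega)$ make
$\mathcal{H}$ a representation of $W$, and $u_k\varphi_z(a)u_k^*=\varphi_{kz}(a)$.
The projection $q=\varphi_z(p)$ does not depend on $z$. Thus
\[
\mathcal{H}\ni\zeta\mapsto(\varphi_z(pa_j)\zeta)_j\in(q\mathcal{H})^{\oplus N}
\]
is a continuous equivariant family of injective linear maps.

By \eqref{loops}, $q\ell^2(W\times[n_m])$ consists of the functions with
$\zeta(s_ih,i)=-\zeta(h,i)$. Inversion of $h$ identifies it with the real
representation $V_2$. Hence $(q\mathcal{H})^{\oplus N}$ embeds in $V_v\oplus R$,
where $R$ is the sum of $N(\lvert\Omega_m\rvert-n_m)$ copies of $\C[W]$. On the
other hand, $\mathcal{H}$ is the sum of $\lvert\Omega_m\rvert$ copies of $\C[W]$. By
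\eqref{most}, it contains $\R\oplus R$. This contradicts Theorem \ref{BU}.

Since $N/2>1$, the algebra $A$ does not have strict comparison. So it is not
$\mathcal{Z}$-stable \cite{R}.

(3) Suppose $\mu(U\cup sU)>1/N$ for all $\mu\in M(X)$. Take a continuous real
function $\theta_0$ with $\theta_0\circ s=-\theta_0$ and
$\{\theta_0\neq0\}=U\cup sU$. By compactness of $M(X)$, there is $\delta>0$ such
that $\mu(\lvert\theta_0\rvert>\delta)>1/N$ for all $\mu$. Approximating $\theta_0$
within $\delta$, we find a continuous real function $\theta$ on some $X_l$ with
$\theta\circ s=-\theta$ and $\mu(\theta\neq0)>1/N$ for all $\mu\in M(X)$.

For $m\geq l$, regard $\theta$ as a function on $X_m$. By \eqref{loops}, the formula
$\xi_z(h,i)=\theta(h^{-1}z,i)$ defines an equivariant map
$Z_m\to V_1\subset V_v$. By Theorem \ref{BU}, it has a zero $z$. By \eqref{most}, the
uniform measure on the $G_m$-orbit $W_mz\times\Omega_m$ gives $\{\theta\neq0\}$ mass
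less than $1/N$. Along a subsequence, the images of these measures converge on every
$X_k$. The limits define $\mu\in M(X)$ with $\mu(\theta\neq0)\leq1/N$, a
contradiction.

Finally, suppose that $s$ has (R). Take $U_1,\dots,U_q$ as in Definition \ref{defR}
(2), whose union has a complement $D$ with $\mu(D)<1/4$ for all $\mu$. The set
$U=\bigcup_{i<j}(U_i\cap sU_j)$ is disjoint from $sU$, and
$U\cup sU=X\setminus(D\cup sD)$ has measure greater than $1/2$ for all $\mu$. We
have just excluded this.
\end{proof}

\begin{remark}
To make the whole action free, one would have to replace $Z_m$ by a free
$W_m$-space. The invariant used here cannot detect an obstruction on such a space.
For $v\geq2$, the representation $V_v$ contains every non-trivial real character at
least twice. So, by Serre's theorem \cite{S}, its mod $2$ Euler class in $H^*(W_m)$
vanishes unless $W_m$ is elementary abelian, and then $\iota$ is null-homotopic on
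every free $W_m$-complex. We do not know whether every non-trivial element of a
free minimal action has the property (R). By Section 3, an affirmative answer would
prove the conjecture stated in the introduction.
\end{remark}

\end{document}
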